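# Strict positivity of the relative Kähler–Einstein current for families of klt pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schumacher proved that the fibrewise Kähler–Einstein metrics of an effectively parametrized family of canonically polarized manifolds induce a strictly positive metric on the relative canonical bundle. We extend this to families of canonically polarized klt pairs, with no equisingularity or smoothability assumption. The curvature is a Kähler current on the whole total space, including the singular points of the fibres. Consequently the Weil–Petersson current is strictly positive at every klt point of the KSB moduli stack.

## 1. Introduction

### Previous results

Schumacher's theorem [S] concerns smooth fibres. Its *semipositivity* part, also obtained by Tsuji [T], has been extended to

* twisted metrics by Păun [P] and conic metrics by Guenancia [G];
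* fibres of general type by Cao–Guenancia–Păun [CGP];
* big transcendental adjoint classes by Li–Păun–Wang–Zhou [LPWZ], and such classes with a normal crossing boundary by Liu–Wan [LW].

For singular metrics these results give a positive current, but no positive lower bound. One obstacle, emphasized in [LPWZ, §2.3], is the lack of regularity in the base direction.

*Strict* positivity of singular Kähler–Einstein metrics is known on a single klt pair, by Chen–Chiu–Hallgren–Székelyhidi–Tô–Tong [C+], after Guedj–Guenancia–Zeriahi [GGZ]. In families, Fu–Xiao [FX] prove strict positivity over a Zariski open set for a different metric, on a direct image. Song–Sturm–Wang [SSW] extend the Weil–Petersson form over singular fibres as a positive current with continuous potentials. Berman–Guenancia [BG] asked under which assumptions such an extension is strictly positive.

### The result

Write $dd^c=i\partial\bar\partial$. A *family of canonically polarized klt pairs* over a reduced complex space $S$ consists of

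* a proper flat map $f:X\to S$ with normal connected fibres of dimension $n\ge1$;
* an $f$-very ample line bundle $L$ and a homomorphism $h:(\Omega^n_{X/S})^{\otimes m}\to L$.

We require that $h$ vanish identically on no $X_s^{\rm reg}$, and that $(X_s,B_s)$ be klt, where $mB_s$ is the closure of the divisor of $h|_{X_s^{\rm reg}}$. Thus $L|_{X_s}=\mathcal O(m(K_{X_s}+B_s))$. Any stable family with klt fibres has this form locally on $S$, with $L=\omega_{X/S}^{[m]}(mB)$. Put $\lambda=1/m$.

Where $f$ is smooth, $X$ has product charts with fibre coordinates $z$. Given a frame of $L$, we identify $h$ with the function $h((dz^1\wedge\dots\wedge dz^n)^{\otimes m})$. Each $L|_{X_s}$ has a unique bounded plurisubharmonic (psh) weight $\phi_s$ with
$$(dd^c\phi_s)^n=e^{\lambda\phi_s}|h|^{-2\lambda}dV,\qquad dV=(dd^c|z|^2)^n. \tag{1}$$
The Kähler–Einstein current of $(X_s,B_s)$ is $\lambda\,dd^c\phi_s$. Together the $\phi_s$ define a weight $\phi$ on $L$. Put $\Omega=dd^c\phi$.

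Call a Zariski tangent vector $\xi\in T_sS$ *trivial* if it has a holomorphic lift $v=\xi+v^\alpha(z)\partial_\alpha$ along $X_s^{\rm reg}$ such that $v(h)/h$ is holomorphic in every chart. The family is *effective at $s$* if only $\xi=0$ is trivial. For $B=0$ this is injectivity of the Kodaira–Spencer map, because a derivation $\mathcal O_X\to\mathcal O_{X_s}$ defined along $X_s^{\rm reg}$ extends by normality.

**Theorem.** *Let $f$ be a family of canonically polarized klt pairs, and let $s_0\in S$. Shrink $S$ so that $S\subset\mathbb C^d$, $X\subset\mathbb P^N\times S$ and $L=\mathcal O(1)$. Let $\rho$ be the Fubini–Study weight. There is $\delta>0$ such that, over a neighbourhood of $s_0$:*

*(a) $\phi$ is locally bounded and psh, and $\phi+|s|^2-\delta(\rho+|s|^2)$ is psh.*

*(b) If the family is effective at $s_0$, then $\phi-\delta(\rho+|s|^2)$ is psh. That is, $\Omega$ is a Kähler current on a neighbourhood of the entire fibre $X_{s_0}$.*

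For smooth fibres over a manifold and $B=0$, part (b) is Schumacher's Main Theorem. The new content is the strict lower bound in the presence of singularities. To my knowledge it was not known even for smooth surfaces acquiring a node. I do not claim the semipositivity in (a) as new, but §4 gives a short proof of it.

**Corollary 1.** *In case (b), with $S$ smooth, the Weil–Petersson current $f_*(\lambda\Omega)^{n+1}$ is a Kähler current near $s_0$. If $S$ is singular, then for every holomorphic map $g$ from a manifold to a fixed neighbourhood of $s_0$, the Weil–Petersson current of the pulled-back family dominates $\delta' g^*dd^c|s|^2$, with $\delta'>0$ independent of $g$.*

Indeed $\Omega^{n+1}\ge\delta\,dd^c|s|^2\wedge\Omega^n$, and $f_*\Omega^n$ is a positive constant. The corollary applies to the reduced semiuniversal KSB deformation of any canonically polarized klt variety. It therefore answers the question of [BG] on the klt locus, in the sense of Kähler currents.

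**Corollary 2.** *Let $Y\to S$ be a smooth projective family of manifolds of general type over a smooth variety, whose family of canonical models is effective. Then the fibrewise Kähler–Einstein metric on $K_{Y/S}$ has strictly positive curvature current wherever the map to the relative canonical model is a local isomorphism.*

Indeed, by finite generation and invariance of plurigenera the canonical models form a family as above, and on this open set the two metrics agree.

**The klt hypothesis cannot be weakened to log canonical.** Let $C$ be a curve of genus at least two, $X=C\times C\to C$, and $B$ the diagonal. This family is effective, but $(K_{X/C}+B)\cdot B=0$. The fibrewise cusp metric has zero Lelong numbers. If its curvature dominated a Kähler form, this intersection number would be positive.

The constant $\delta$ comes from a compactness argument and is not explicit. Non-reduced bases are not treated.

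### Method

We first prove semipositivity and use it to differentiate (1) twice in the base direction on almost every fibre. On such a fibre, a trace taken with respect to the total-space form $\Omega$ satisfies a Chern–Lu inequality for the fibre Laplacian. We show that the singularities contribute no flux to this inequality. This reduces the estimate to a compact part of the smooth locus, where its failure produces a trivial tangent vector.

## 2. Notation and quoted results

We shrink $S$ around $s_0$ freely. Constants $C$ are independent of $s$ unless stated otherwise. Let $Z_0,\dots,Z_N$ be the homogeneous coordinates, and put
$$\rho=\log\sum|Z_j|^2,\quad \theta=dd^c\rho,\quad u=\phi-\rho,\quad \mu_s=e^{\lambda\rho}|h|^{-2\lambda}dV,\quad V=\int_{X_s}\theta^n .$$
Then $\omega=\omega_s=\theta+dd^cu_s$ satisfies $\omega^n=e^{\lambda u}\mu_s$. Write $\Delta=\operatorname{tr}_\omega dd^c$ for the fibre Laplacian.

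Let $\Sigma$ be the analytic set where $f$ is not smooth or $h$ vanishes, and let $M=X\setminus\Sigma$. Each $M_s=X_s^{\rm reg}\setminus\operatorname{Supp}B_s$ is connected. Choose homogeneous polynomials $P_i$ of a common degree, with coefficients holomorphic on $S$, that cut out $\Sigma$. Put $G=\sum\|P_i\|^2_{FS}$, scaled so that $G\le1$.

Besides standard pluripotential and elliptic theory, we use the following results.

**(Q1)** [EGZ; BBEGZ, App. B] Equation (1) has a unique bounded solution. The equation $(\theta+dd^cw)^n=\Phi\mu_s$, with $\Phi$ smooth and positive and $\int\Phi\mu_s=V$, also has a bounded solution. Both are smooth on $M_s$.

**(Q2)** [C+, Thm. 1.1] For each $s$ there is $\delta_s>0$ with $\omega_s\ge\delta_s\theta$.

**(Q3)** [GP, §6] Near a point where $X_s$ is smooth and $B_s=\varkappa\{z^1=0\}$, the metric $\omega_s$ is quasi-isometric to $|z^1|^{-2\varkappa}|dz^1|^2+\sum_{\alpha>1}|dz^\alpha|^2$.

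**(Q4)** [DGG, Thm. A, applied on a resolution] Suppose $\int e^{-\alpha(w-\sup w)}\theta^n\le C$ for all $\theta$-psh $w$ on $X_s$. If $w$ is bounded and $(\theta+dd^cw)^n$ has density of norm at most $C$ in $L^p(\theta^n)$, $p>1$, then $\operatorname{osc}w$ is bounded in terms of $n,V,\alpha,p,C$.

**(Q5)** [BP, Thm. 0.1] Let $Y\to D$ be a smooth projective family and $\mathcal N$ a line bundle with a psh weight. Then the fibrewise Bergman kernel metric on $K_{Y/D}+\mathcal N$ has positive curvature current, unless the kernel vanishes identically.

**(Q6)** [BB, Thm. A] Let $L$ be big on a projective manifold, with a smooth semipositive weight $\rho$, and let $\mu$ be a Bernstein–Markov measure. For continuous $w$, let $\mathcal G_k(w)$ be the form $\int|\cdot|^2e^{-k(\rho+w)}\mu$ on $H^0(L^k)$. Then
$$-\frac{1}{k\,h^0(L^k)}\log\frac{\det\mathcal G_k(w)}{\det\mathcal G_k(0)}\longrightarrow\mathcal E(Pw).$$
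Here $Pw$ is the $\theta$-psh envelope, and $\mathcal E$ is the Monge–Ampère energy, normalized by $\mathcal E(a)=a$ for constants $a$.

**(Q7)** (Inversion of adjunction [KM, Thm. 5.50].) If a pair restricts to a klt pair on a normal Cartier divisor, then it is klt near that divisor. This also holds for complex spaces, the required vanishing theorem being in [N].

**(Q8)** [FN, Thm. 5.3.1] An upper semicontinuous function on a complex space is psh if it is subharmonic along every holomorphic disc.

**(Q9)** (See [KP].) A canonically polarized klt pair has a finite automorphism group.

## 3. Uniform estimates on the fibres

Over a disc, estimates like Lemmas 1 and 2 appear in [DGG]. We need them over an arbitrary base.

**Lemma 1.** *There are $\epsilon>0$ and $p>1$ such that $\int_{X_s}G^{-\epsilon}\mu_s\le C$ and $\|\mu_s/\theta^n\|_{L^p(\theta^n)}\le C$.*

*Proof.* We combine Viehweg's fibre power trick with an averaging argument in the spirit of Demailly–Kollár. After pulling back to a resolution of $S$ and using compactness, we may assume that $S$ is a ball in $\mathbb C^d$.

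Consider on $M$ the density $F=\mu_s/\theta^n$, its differential, and the $\theta$-horizontal lifts of the coordinate fields of $S$. Their norms are subanalytic and locally bounded on $M$. By the Łojasiewicz inequality they are bounded by a constant times a negative power of $G$. In particular the second assertion follows from the first, since $\int F^p\theta^n=\int F^{p-1}\mu_s$.

Fix a smooth function $0\le\chi_0\le1$ supported in $[1/2,4]$ and equal to $1$ on $[1,2]$. Put $I_r(s)=\int\chi_0(G/r)\mu_s$. Differentiating along the horizontal lifts gives $|dI_r|\le Cr^{-a}$ for some $a>0$.

Choose $P=P_i$ not identically zero on $X_{s_0}$. Choose a rational $0<\epsilon\le1/2$ such that $(X_{s_0},B_{s_0}+2\epsilon\operatorname{div}P)$ is klt, and an integer $k\ge4d(a+1)/\epsilon$. The $k$-fold fibre power of $(X,B+2\epsilon\operatorname{div}P)$ has klt central fibre. Applying (Q7) along a flag of linear subspaces of $S$ shows that its total space is klt near that fibre. By the integrability criterion for klt singularities and Fubini's theorem, on a smaller ball $S'$,
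$$\int_{S'}\Big(\int_{X_s}\|P\|^{-4\epsilon}\mu_s\Big)^k\,ds<\infty .$$
Since $G\ge\|P\|^2$, we get $\|I_r\|_{L^k(S')}\le Cr^{2\epsilon}$. Comparing $I_r(s)$ with its mean over the ball of radius $r^{a+1}$ gives, for small $r$ and $s$ near $s_0$,
$$I_r(s)\le Cr+Cr^{2\epsilon-2d(a+1)/k}\le Cr^{3\epsilon/2}.$$
Now sum $r^{-\epsilon}I_r$ over dyadic $r$. ∎

**Lemma 2.** *There is $\alpha>0$ such that $\int_{X_s}e^{-\alpha w}\theta^n\le C$ for all $\theta$-psh $w$ on $X_s$ with $\sup w=0$.*

*Proof.* The space of $n$-planes in $T\mathbb P^N|_{X_{s_0}}$ is compact. So there are finitely many linear projections $\pi$ to $\mathbb P^n$, with centres disjoint from all $X_s$, such that $\theta^n\le C\sum_\pi\pi^*\omega_{FS}^n$ on $X_s$.

Fix one of them. Adding a fixed bounded function to $w$ gives a $\pi^*\omega_{FS}$-psh function $w'\le0$ with $\sup w'\ge-C$. Its trace $T(y)=\sum_{\pi(x)=y}w'(x)$ is $(\deg X_s)\,\omega_{FS}$-psh, and $\pi^*T\le w'$. By Skoda's uniform estimate on $\mathbb P^n$, it suffices to prove $\sup T\ge-C$.

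Fix a closed ball $U\subset\mathbb P^n$ over which every $X_s\to\mathbb P^n$ is unramified. The function $\max_{\pi(x)=y}w'(x)$ is $\omega_{FS}$-psh with supremum at least $-C$. Hence it is at least $-C'$ somewhere in $U$. Since $X_{s_0}^{\rm reg}$ is connected, $\pi^{-1}(U)\cap X_s$ lies in a fixed connected finite chain of product charts. The submean inequality along this chain bounds $w'$ in $L^1(\pi^{-1}(U)\cap X_s)$. Thus $\int_UT\ge-C$. ∎

**Proposition 3.**

1. *$|u|\le C$.*
2. *There is $r_0>0$ with the following property. Put $\mathcal K=\{G\ge r_0\}$. Each $\mathcal K_s$ is nonempty, and there is $b\in C^\infty(M_s)$ with $|b|\le C$ and $\Delta b\ge1$ outside $\mathcal K_s$.*
3. *$u$ and all its fibre derivatives are continuous on $M$.*
4. *$u$ is upper semicontinuous on $X$.*

*Proof.* (1) We have $C^{-1}\le\mu_s(X_s)\le C$ and $\int e^{\lambda u}\mu_s=V$. Lemmas 1 and 2 and Hölder's inequality give $\int(\sup u_s-u_s)\mu_s\le C$. With Jensen's inequality this yields $|\sup u_s|\le C$. Now apply (Q4).

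(2) Let $a=2^ne^{\lambda\sup u}$. By Lemma 1, choose $r_0$ with $a\,\mu_s(G<2r_0)\le V/2$ for all $s$. There are then uniformly bounded smooth positive functions $\Phi_s$ with $\int\Phi_s\mu_s=V$ and $\Phi_s\ge a$ on $\{G\le r_0\}$. Solve $(\theta+dd^cw)^n=\Phi_s\mu_s$ with $\sup w=0$, and put $b=w-u$. By (Q4), $|b|\le C$. Outside $\mathcal K_s$, the arithmetic–geometric mean inequality gives $\Delta b\ge2n-n\ge1$.

(3) The Chern–Lu inequality gives $\Delta\log\operatorname{tr}_\omega\theta\ge-\lambda-C_0\operatorname{tr}_\omega\theta$. By (Q2), for small $\epsilon>0$ the function
$$\log\operatorname{tr}_\omega\theta-(C_0+2)u+\epsilon\log G$$
attains its maximum in $M_s$. Its Laplacian is at least $\operatorname{tr}_\omega\theta-C$. Using (1) and letting $\epsilon\to0$, we obtain $\omega_s\ge\theta/C$ uniformly.

The equation and the Evans–Krylov and Schauder estimates now bound all fibre derivatives on compact subsets of $M$. If $s_j\to s$, any limit of the $u_{s_j}$ is a bounded solution on $M_s$. It extends to a bounded solution on $X_s$, so it equals $u_s$.

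(4) Let $x_j\to x$, with $x_j\in X_{s_j}$ and $x\in X_s$. A general linear projection $\pi$ presents the fibres near $x$ as finite covers of a ball, with $x$ the only point of the local piece of $X_s$ over $\pi(x)$. The maxima of $\phi_{s_j}$ over the sheets are uniformly bounded psh functions on the ball. By (3), they converge almost everywhere to the corresponding function for $\phi_s$. Hartogs' lemma gives $\limsup\phi(x_j)\le\phi(x)$. ∎

For a holomorphic disc $\gamma:D\to S$, possibly constant, let $X_\gamma$ and $M_\gamma$ denote the pull-backs. The space $X_\gamma$ is normal.

**Lemma 4.** *Let $\psi=\phi-a\rho+a'|s|^2$ with $a,a'\in\mathbb R$. If $\psi$ is psh on $M_\gamma$ for every disc $\gamma$, then it is psh on $X$.*

*Proof.* Being locally bounded, $\psi|_{M_\gamma}$ has a psh extension to $X_\gamma$. On each normal fibre, this extension and $\psi$ are quasi-psh and agree off a proper analytic subset. So they agree everywhere. Every disc in $X$ lifts to a section of some $X_\gamma$. Apply Proposition 3(4) and (Q8). ∎

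In §§4–6 we work over a disc $\gamma$ with coordinate $t$.

## 4. Semipositivity

**Proposition 5.** *$\phi$ is psh on $M_\gamma$, and hence on $X$.*

*Proof.* We use Berman's contraction [B] and a variational argument of the kind used in [BBGZ].

Take a log resolution $\pi:Y\to X_\gamma$ and write $K_{Y/D}+E'=\lambda\pi^*L+E$, with $E,E'\ge0$ and $E$ exceptional. Since $u$ is continuous on $M$, we may discard a discrete set of parameters. So assume that $D$ is a small disc over which $Y$ is smooth, $\pi$ is a fibrewise log resolution, and $E$ is fibrewise exceptional.

For large $k$, let $d_k=h^0(X_t,L^k)$. For $w\in C^0(Y_t)$ consider the Hermitian form
$$H_k(w)=\int|\cdot|^2e^{-k\rho-(k-\lambda)w}\mu_t .$$
With an orthonormal basis $(e_i)$ for this form, put
$$T_kw=\frac1k\log\Big(\frac V{d_k}\sum|e_i|^2e^{-k\rho}\Big).$$
The map $T_k$ is increasing, and $T_k(w+a)=T_kw+(1-\lambda/k)a$ for constants $a$. It is therefore a contraction. Let $w_k$ be its fixed point.

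The form $H_k(w)$ is the adjoint $L^2$ form for $\mathcal N=k\pi^*L+\lceil E\rceil-K_{Y/D}$. The weight on $\mathcal N$ is $(k-\lambda)(\rho+w)$ plus the canonical weight of the effective divisor $E'+\lceil E\rceil-E$. Its Gram matrices are continuous in $t$, by Lemma 1. By (Q5), $T_k$ thus preserves continuous $\theta$-psh functions on $Y$. Iterating from $0$ shows that $w_k$ is $\theta$-psh on $Y$.

At the fixed point the normalized Bergman measure equals $e^{\lambda w_k}\mu_t/V$. Hence $\int e^{\lambda w_k}\mu_t=V$. As in Proposition 3(1), the fibrewise suprema and $L^1$ norms of the $w_k$ are uniformly bounded. It therefore suffices to show that $w_k\to u$ in $L^1$ on each fibre.

Put
$$\mathcal L_k(w)=-\frac1{(k-\lambda)d_k}\log\frac{\det H_k(w)}{\det H_k(0)},\qquad J(w)=\frac1\lambda\log\int e^{\lambda w}\mu_t .$$
The functional $\mathcal L_k$ is increasing and satisfies $\mathcal L_k(w+a)=\mathcal L_k(w)+a$. It is concave, by Hölder's inequality and the integral formula for a Gram determinant. Its differential is the normalized Bergman measure. So $w_k$ is a critical point of the concave functional $\mathcal L_k-J$, and maximizes it.

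Some negative power of the density of $\mu_t$ is integrable. Hölder's inequality and the submean inequality then show that $\mu_t$ is Bernstein–Markov. By (Q6), $\mathcal L_k(w)\to\mathcal E(Pw)$ for continuous $w$.

Let $w_\infty$ be an $L^1$ limit of a subsequence, and take continuous functions $g\ge w_\infty$ and $g'\ge u$. Hartogs' lemma gives $w_k\le g+o(1)$. Hence
$$\mathcal E(Pg')-J(g')\le\liminf\,(\mathcal L_k-J)(w_k)\le\mathcal E(Pg)-J(w_\infty).$$
Letting $g\downarrow w_\infty$ and $g'\downarrow u$ gives $(\mathcal E-J)(u)\le(\mathcal E-J)(w_\infty)$. On the other hand, concavity of $\mathcal E$ and Jensen's inequality give
$$\mathcal E(w_\infty)-\mathcal E(u)\le\frac1V\int(w_\infty-u)\,\omega^n\le J(w_\infty)-J(u).$$
Equality in Jensen's inequality forces $w_\infty-u$ to be constant. The normalization makes this constant zero. ∎

## 5. Differentiating on almost every fibre

Fix a countable atlas of product charts of $M$ and pull it back by $\gamma$. Use the frames in which $h=1$, so that $\log\det(\phi_{\alpha\bar\beta})=\lambda\phi$. Write $g_{\alpha\bar\beta}=\phi_{\alpha\bar\beta}$. Since $\phi$ is bounded and psh, it lies in $W^{1,2}_{\rm loc}$.

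**Lemma 6.** *For almost every $t_0$ there are, in each chart, smooth functions $p(z)$ and $q(z)$, with $q$ real, such that*
$$\Delta p=\lambda p,\qquad\Delta q=\lambda q+|\partial\bar\partial p|^2. \tag{2}$$
*Put $\tilde\phi=\phi(z,t_0)+2\operatorname{Re}((t-t_0)p)+|t-t_0|^2q$. At almost every point of the fibre, $d\tilde\phi$ is the weak differential of $\phi$, and $dd^c\tilde\phi$ is the absolutely continuous part $\Omega_{ac}$ of $\Omega$.*

*Proof.* Work in a chart $U\times D'$, and let $\mathbb D$ be the unit disc. For $\zeta\in\mathbb D$ put
$$d_r(z,\zeta)=r^{-1}\big(\phi(z,t_0+r\zeta)-\phi(z,t_0)\big).$$
Let $t_0$ be an $L^2$ Lebesgue point of $t\mapsto\partial_t\phi(\cdot,t)\in L^2(U)$, with value $p$. Integration along rays and Minkowski's inequality give $d_r\to2\operatorname{Re}(\zeta p)$ in $L^2(U\times\mathbb D)$.

Subtracting the equations on the two fibres gives $a_r^{\bar\beta\alpha}(d_r)_{\alpha\bar\beta}=\lambda d_r$, where
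$$a_r=\int_0^1(g+xr\,\partial\bar\partial d_r)^{-1}dx .$$
By Proposition 3(3), $a_r\to g^{-1}$ smoothly in $z$, uniformly in $\zeta$. Interior estimates bound $d_r$ in $L^2(\mathbb D;C^k(U'))$ for all $k$ and all $U'\Subset U$. By interpolation, $d_r$ converges in these spaces. Hence $p$ is smooth and $\Delta p=\lambda p$. Interior estimates for $p$ also show that the distribution $\phi_{t\bar\beta}$ is the function $p_{\bar\beta}$.

Let $q_r=\frac2r\operatorname{mean}_{\mathbb D}d_r\ge0$. Taylor's formula for $\log\det$ gives
$$(\Delta-\lambda)q_r=2\operatorname{mean}_{\mathbb D}\int_0^1(1-x)\,|\partial\bar\partial d_r|^2_{g+xr\partial\bar\partial d_r}\,dx\longrightarrow|\partial\bar\partial p|^2$$
locally uniformly.

Disintegrate the positive measure $\phi_{t\bar t}$ as $\nu_t\otimes dA(t)+\nu'$, where $\nu'$ lies over a null set of parameters. For a countable dense family of test functions $\eta\ge0$, apply Jensen's formula and Lebesgue differentiation to the subharmonic functions $t\mapsto\int\eta\,\phi(\cdot,t)\,dV$. This shows that $q_r\,dV\to\nu_{t_0}$ weakly for almost every $t_0$.

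By elliptic regularity, $\nu_{t_0}=q\,dV$ with $q$ a smooth solution of (2). In particular $\nu_t\otimes dA$ is the absolutely continuous part of $\phi_{t\bar t}$. ∎

For almost every $t_0$, the last assertion of the lemma shows that these data are compatible between charts and that $dd^c\tilde\phi\ge0$ along the fibre. On such a fibre, first derivatives of $\phi$ and $u$ are computed from $\tilde\phi$. Define
$$v=\partial_t-g^{\bar\beta\alpha}p_{\bar\beta}\partial_\alpha,\qquad A=\bar\partial v,\qquad c=\Omega_{ac}(v,\bar v)=q-|\bar\partial p|^2\ge0 .$$
By (2) and $\operatorname{Ric}\omega=-\lambda\omega$, Bochner's formula reads $\Delta|\bar\partial p|^2=|A|^2+|\partial\bar\partial p|^2+\lambda|\bar\partial p|^2$. We recover Schumacher's identity
$$(\lambda-\Delta)c=|A|^2. \tag{3}$$
The equation $\Delta p=\lambda p$ can also be written as
$$\partial_\alpha v^\alpha+\lambda\,v(\phi)-\lambda\,v(h)/h=0. \tag{4}$$
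The left side of (4) is independent of the chart and of the frame.

Put
$$\nabla Z_j=\partial Z_j-Z_j\partial\phi,\qquad\sigma_j=\nabla_vZ_j,\qquad|\sigma|^2=\sum|\sigma_j|^2e^{-\phi}.$$
Direct computation gives
$$\Gamma:=e^{-\phi}\sum i\nabla Z_j\wedge\overline{\nabla Z_j}=e^{-u}(\theta+i\partial u\wedge\bar\partial u),\qquad\Gamma(v,\bar v)=|\sigma|^2. \tag{5}$$
Since $v$ is $\Omega_{ac}$-orthogonal to the fibre, we have on the fibre
$$\bar\partial(v\phi)=A^\alpha\phi_\alpha,\qquad\bar\partial\sigma_j=A^\alpha\nabla_\alpha Z_j. \tag{6}$$

For $\varepsilon>0$ let $\Omega_\varepsilon=\Omega_{ac}+\varepsilon\,i\,dt\wedge d\bar t$, and put
$$Q_\varepsilon=e^{-u}+\operatorname{tr}_{\Omega_\varepsilon}\Gamma=e^{-u}+\operatorname{tr}_\omega\Gamma+\frac{|\sigma|^2}{c+\varepsilon}.$$

**Lemma 7.** $\Delta\log Q_\varepsilon\ge-(n+1+\lambda)$.

*Proof.* We first prove a general inequality. Let $\Psi(y,t)$ be smooth and strictly psh. Indices $a,b$ refer to the variables $y$, and $i,j,k$ to all variables. Let $R=\log\det(\Psi_{a\bar b})$, and let $\Delta'$ be the Laplacian of the slices $t=\text{const}$. Let $F_l$ be holomorphic functions whose differentials do not all vanish. We claim that, at any point,
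$$dd^cR\le\Lambda\,dd^c\Psi\quad\Longrightarrow\quad\Delta'\log\sum|dF_l|^2_{dd^c\Psi}\ge-\Lambda. \tag{7}$$

A linear change of coordinates preserving the slices makes $\Psi_{i\bar j}=\delta_{ij}$ at the point. The curvature of $dd^c\Psi$ there is
$$\Theta_{i\bar ja\bar a}=-\Psi_{i\bar ja\bar a}+\sum_k\Psi_{ia\bar k}\overline{\Psi_{ja\bar k}},$$
whereas
$$\partial_i\partial_{\bar j}R=\sum_a\Psi_{i\bar ja\bar a}-\sum_{a,b}\Psi_{ia\bar b}\overline{\Psi_{ja\bar b}}.$$
Hence, as Hermitian matrices,
$$\sum_a\Theta_{i\bar ja\bar a}=-\partial_i\partial_{\bar j}R+\sum_a\Psi_{ia\bar t}\overline{\Psi_{ja\bar t}}\ge-\Lambda\delta_{ij}.$$
The standard curvature inequality for the logarithm of the norm of the holomorphic section $(dF_l)$ of a sum of cotangent bundles now gives (7).

Introduce a new variable $w\in\mathbb C$, and take
$$y=(w,z),\qquad\Psi=\exp\big(w+\bar w+\tilde\phi+\varepsilon|t-t_0|^2\big),\qquad F_l=e^wZ_l .$$
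Along $t=t_0$, with $\varpi=dw+\partial\phi$,
$$dd^c\Psi=\Psi\,(\Omega_\varepsilon+i\varpi\wedge\bar\varpi),\qquad dF_l=e^w(Z_l\varpi+\nabla Z_l).$$
So $\sum|dF_l|^2=Q_\varepsilon$, and $\Delta'=\Psi^{-1}\Delta$ on functions of $z$.

Moreover $R=(n+1)\log\Psi+\log\det(\tilde\phi_{\alpha\bar\beta})$. Equations (1) and (2) say that $dd^c\log\det(\tilde\phi_{\alpha\bar\beta})=\lambda\Omega_{ac}$ along $t=t_0$. Thus (7) applies with $\Lambda=(n+1+\lambda)/\Psi$. ∎

**Lemma 8.** *For almost every $t$, the functions $c$, $|\sigma|^2$ and all $Q_\varepsilon$ lie in $L^1(M_t,\omega^n)$.*

*Proof.* Let $T=dd^c(\phi+C\rho+e^u)$, with $C\ge2\sup e^u$. By (5), $T\ge\Omega+\delta_0\Gamma$ for some $\delta_0>0$. The current $T$ has bounded potentials on a resolution of $X_\gamma$. So $T^{n+1}$ has finite mass over compact subsets of $D$. By mollification and Fatou's lemma,
$$T^{n+1}\ge(T_{ac})^{n+1}\ge(c+\delta_0|\sigma|^2)\,\omega^n\wedge i\,dt\wedge d\bar t .$$
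Fubini's theorem handles $c$ and $|\sigma|^2$. Finally, $\operatorname{tr}_\omega\Gamma$ is integrable because $u_t$ is bounded and $\theta$-psh. ∎

Call $t$ *good* if all the conclusions of this section hold at $t$. Almost every $t$ is good.

## 6. The singularities carry no flux

**Lemma 9.** *Let $t$ be good and $H=\log Q_\varepsilon$. There are $\eta_j\in C_c^\infty(M_t)$, with $0\le\eta_j\le1$ and eventually equal to $1$ on every compact set, such that*
$$\int(1+H^+)\,|\Delta\eta_j|\,\omega^n\to0. \tag{8}$$

*Proof.* In this proof constants may depend on the fibre and on $\varepsilon$. Let $\Sigma'$ be the union of the singular loci of $X_t$ and of $\operatorname{Supp}B_t$. It has codimension at least two. Fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=0$ on $(-\infty,-2]$ and $\chi=1$ on $[-1,\infty)$. Omit Step 1 if $\Sigma'$ is empty, and Steps 2 and 3 if $B_t=0$.

*Step 1: cutting off $\Sigma'$.* Let $\ell=\log\sum\|P_i'\|^2_{FS}$, where the $P'_i$ have degree $a$ and cut out $\Sigma'$. On a resolution principalizing their ideal,
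$$a\theta+dd^c\ell=2\pi[E]+\theta',$$
where $\theta'\ge0$ is smooth and $E$ is exceptional. Since $E\cdot L^{n-1}=0$,
$$\int(\theta'-a\theta)\wedge\omega^{n-1}=0 .$$

Choose a smooth convex function $\kappa$ that is constant on $(-\infty,-3]$, has $\kappa'=1$ on $[-1/2,\infty)$, and has $\kappa''>0$ on $[-2,-1]$. Stokes' theorem, applied to the smooth function $R\kappa(\ell/R)$, gives
$$\frac1R\int\kappa''(\ell/R)\,i\partial\ell\wedge\bar\partial\ell\wedge\omega^{n-1}=-\int\kappa'(\ell/R)(\theta'-a\theta)\wedge\omega^{n-1}.$$
The right side tends to zero as $R\to\infty$, because these measures do not charge analytic sets. For the same reason, the mass of $(\theta'+a\theta)\wedge\omega^{n-1}$ on $\{\ell\le-R\}$ tends to zero. Hence $\chi_R=\chi(\ell/R)$ satisfies
$$\int|\Delta\chi_R|\,\omega^n=o(1/R).$$

By (Q2) we also have $|\Delta\chi_R|\le Ce^{2R}$. On $\{H>6R\}$ we have $1+H\le Ce^{-3R}Q_\varepsilon$. Lemma 8 now gives
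$$\int(1+H^+)|\Delta\chi_R|\,\omega^n\le(1+6R)\,o(1/R)+Ce^{-R}\int Q_\varepsilon\,\omega^n\to0. \tag{9}$$

*Step 2: cutting off the boundary.* Define $\ell_B$ in the same way from generators of the reduced ideal of $\operatorname{Supp}B_t$, and put $\zeta_j=\chi(\ell_B/j)$. In a chart as in (Q3), $\ell_B-\log|z^1|^2$ is smooth. Let $\eta\in C_c^\infty(X_t\setminus\Sigma')$. By (Q3) and $\varkappa<1$,
$$|\Delta(\eta\zeta_j)-\zeta_j\Delta\eta|\,\omega^n\le C_\eta\,\mathbf 1_{\{-2j\le\ell_B\le-j\}}\,\frac{dV}{j^2|z^1|^2}. \tag{10}$$
The right side has mass $O(1/j)$.

By (3), the bounded function $c^{(k)}=k(1-e^{-c/k})\le c$ satisfies $\Delta c^{(k)}\le\lambda c-e^{-c/k}|A|^2$. Integrate this against $\eta\zeta_j$, with $\eta\ge0$. Let $j\to\infty$ using (10), and then let $k\to\infty$. We obtain
$$\int\eta|A|^2\omega^n\le\int c\,(\lambda\eta+|\Delta\eta|)\,\omega^n<\infty. \tag{11}$$

*Step 3: growth near the boundary.* In the same chart, $\phi$ is bounded, $0\le\phi_{1\bar1}\le C|z^1|^{-2\varkappa}$, and $0\le\phi_{\alpha\bar\alpha}\le C$ for $\alpha>1$. The Riesz representation on coordinate discs gives $|\phi_\alpha|\le C$ for $\alpha>1$, and
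$$|\phi_1|\le C+C\int_{|w|<1}\frac{dA(w)}{|z^1-w|\,|w|^{2\varkappa}}\le C|z^1|^{-\varkappa}.$$
So $\operatorname{tr}_\omega\Gamma$ is locally bounded on $X_t\setminus\Sigma'$. By (6), (11), (Q3) and Lemma 8, both $\sigma_l$ and $\partial\sigma_l/\partial\bar z^1$ lie in $L^2(dV)$.

On almost every $z^1$-disc, $\sigma_l$ differs from the Cauchy transform of $\partial\sigma_l/\partial\bar z^1$ by an $L^2$ holomorphic function on the punctured disc. Such a function extends over the puncture. Hence $\sigma_l$ is in $W^{1,2}$ on a smaller disc, and the square of this norm is integrable in the remaining variables.

For a $W^{1,2}$ function on a disc, Cauchy–Schwarz along radii bounds its mean square on a small circle of radius $r$ by $C\log(1/r)$ times its squared norm. So the Euclidean mean of $Q_\varepsilon$ over $\{|z^1|=r\}$ is $O(\log(1/r))$. By Jensen's inequality, the mean of $H^+$ is $O(\log\log(1/r))$. The integral of $1+H^+$ against the right side of (10) is therefore $O(j^{-1}\log j)$.

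Together with (9), this shows that the functions $\chi_R\zeta_{j(R)}$ satisfy (8) if $j(R)$ grows fast enough. ∎

**Proposition 10.** *There is $C$, independent of $\gamma$, of the good parameter $t$ and of $\varepsilon$, such that*
$$\sup_{M_t}Q_\varepsilon\le C\sup_{\mathcal K_t}Q_\varepsilon,\qquad\inf_{\mathcal K_t}c\le C\inf_{M_t}c .$$

*Proof.* Let $H$ be either $\log Q_\varepsilon$ or $-\log(c+\varepsilon)$, and put $a=n+1+\lambda$. By Lemma 7 or by (3), $\Delta H\ge-a$. In both cases (8) holds, since the second function is bounded above.

Take $b$ from Proposition 3(2). The use of an auxiliary Monge–Ampère solution as a barrier follows Guo–Phong–Song–Sturm [GPSS]. Put
$$w=\Big(H+ab-\sup_{\mathcal K_t}(H+ab)-1\Big)^+ .$$
This function vanishes near $\mathcal K_t$ and is subharmonic on $M_t$. By (8), $\int\eta_j\,\Delta w=\int w\,\Delta\eta_j\to0$, so $w$ is harmonic. It is nonnegative and vanishes somewhere on the connected manifold $M_t$, so $w=0$.

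Thus $\sup H\le\sup_{\mathcal K_t}H+2a\sup|b|+1$. For the second assertion, let $\varepsilon\to0$. ∎

## 7. Proof of the Theorem

Put $\vartheta=1$ in case (a) and $\vartheta=0$ in case (b).

**Proposition 11.** *After shrinking $S$, there is $C$ such that for every disc $\gamma$ and every good $t$, with $\xi=\gamma'(t)$,*
$$|\xi|^2+\sup_{\mathcal K_t}|\sigma|^2\le C\Big(\inf_{\mathcal K_t}c+\vartheta|\xi|^2\Big).$$

*Proof.* Suppose not. Both sides scale in the same way when $t$ is rescaled. So there are discs with good fibres over points $s_k\to s_0$ such that
$$|\xi_k|^2+\sup_{\mathcal K_{s_k}}|\sigma^{(k)}|^2=1,\qquad\inf_{\mathcal K_{s_k}}c_k+\vartheta|\xi_k|^2\to0 .$$
We pass to subsequences freely, and compare fibres using the fixed product charts of $M$. We may assume $\xi_k\to\xi\in T_{s_0}S$. By Proposition 3(3), the fibre metrics converge smoothly on compact sets.

By (3), $c_k$ is a nonnegative supersolution: $\Delta c_k\le\lambda c_k$. The weak Harnack inequality [GT, Thm. 8.18], applied along chains of charts in the connected manifold $M_{s_0}$, gives $c_k\to0$ in $L^1_{\rm loc}$. Integrating (3) against test functions then gives $A_k\to0$ in $L^2_{\rm loc}$.

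On $\mathcal K$, the function $e^{-u}+\operatorname{tr}_\omega\Gamma$ is uniformly bounded. So Proposition 10 with $\varepsilon=1$ yields
$$|\sigma^{(k)}|^2\le C(1+c_k)\quad\text{on all of }M_{s_k}. \tag{12}$$
By (5), the functions $v_k^\alpha$ and $v_k(\phi)$ are bounded in $L^2_{\rm loc}$. Hence so is $p_k=v_k(\phi)-v_k^\alpha\phi_\alpha$. Since $\Delta p_k=\lambda p_k$, we may assume that the $p_k$ converge smoothly on compact sets.

Consequently $v_k\to v$, where $v$ is a lift of $\xi$ along $M_{s_0}$. Also $v_k(\phi)\to\tau$ and $\sigma_j^{(k)}\to\sigma_j=v(Z_j)-\tau Z_j$. Since $A_k\to0$, the field $v$ is holomorphic, and so is $\tau$ by (6). From (12) and the normalization,
$$|\sigma|^2\le C\ \text{ on }M_{s_0},\qquad|\xi|^2+\sup_{\mathcal K_{s_0}}|\sigma|^2\ge1. \tag{13}$$

Take a chart and a frame of $L$ around a point of $X_{s_0}^{\rm reg}\cap\operatorname{Supp}B_{s_0}$. By (5) and (13), $v$ is bounded. Since some $Z_j$ is nonzero at the point, $\tau$ is bounded in this frame. So both extend holomorphically across the boundary. Passing to the limit in (4) gives
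$$v(h)/h=\tau+m\,\partial_\alpha v^\alpha, \tag{14}$$
and the right side is holomorphic. Hence $\xi$ is trivial.

It follows that $\xi=0$: by effectivity if $\vartheta=0$, and by the choice of the sequence if $\vartheta=1$. So $v$ is a vector field on $X_{s_0}^{\rm reg}$ tangent to $B_{s_0}$. By normality it extends to $X_{s_0}$, and it generates automorphisms of the pair. By (Q9), $v=0$. Then (14) gives $\tau=0$, so $\sigma=0$. This contradicts (13). ∎

We now finish the proof. Fix a disc $\gamma$ and a good $t$. By Proposition 11, $Q_{\varepsilon+\vartheta|\xi|^2}\le C$ on $\mathcal K_t$ for every $\varepsilon>0$. By Proposition 10, such a bound holds on all of $M_t$. A bound on the trace of a semipositive form bounds the form. Letting $\varepsilon\to0$, we get
$$\Gamma\le C\big(\Omega_{ac}+\vartheta\,dd^c|\gamma|^2\big).$$

The same two propositions give $|\xi|^2\le C(c+\vartheta|\xi|^2)$ on $M_t$. Also $\Omega_{ac}\ge c\,i\,dt\wedge d\bar t$. Almost every $t$ is good, and $\Omega\ge\Omega_{ac}$ by Proposition 5. Using (5) and $|u|\le C$, we obtain the inequality of currents
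$$\Omega+\vartheta\,dd^c|\gamma|^2\ \ge\ \delta\big(\theta+dd^c|\gamma|^2+i\partial u\wedge\bar\partial u\big)\quad\text{on }M_\gamma ,$$
with $\delta>0$ independent of $\gamma$.

By Lemma 4, $\phi+\vartheta|s|^2-\delta(\rho+|s|^2)$ is psh on $X$. Together with Propositions 3 and 5, this proves (a) and (b). ∎
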